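\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\nl}{\triangleleft}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}
\title[The degree of subgroup growth]{The degree of subgroup growth of nilpotent groups and the number of orders in a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degree of subgroup growth of every finitely generated nilpotent group of Hirsch length $h$, up to an error $O(h^{11/12})$, in terms of the abelianizations of its subgroups of finite index. The same formula governs the subring growth of Lie and associative rings. We obtain the asymptotics of the degrees of subgroup growth and of normal subgroup growth of $\bfG(\mcO_K)$ as $[K:\Q]\to\infty$, for every unipotent group scheme $\bfG$. We also show that the exponent of growth of the number of orders in a number field of degree $n$ is $(3-2\sqrt2)n+O(n^{11/12})$.
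\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a non-trivial finitely generated torsion-free nilpotent group of Hirsch length $h$, with $a_m(G)$ subgroups and $a_m^\nl(G)$ normal subgroups of index $m$. Following \cite{GSS}, put
$$\zeta_G(s)=\sum_{m\ge1}a_m(G)m^{-s},\qquad \zeta^\nl_G(s)=\sum_{m\ge1}a^\nl_m(G)m^{-s}.$$
The abscissae of convergence $\alpha(G)$ and $\alpha^\nl(G)$ of these series are the \emph{degrees} of subgroup growth and of normal subgroup growth. Thus $G$ has $X^{\alpha(G)+o(1)}$ subgroups of index at most $X$. We use the same notation for the subrings and the two-sided ideals of a ring $L$ with additive group $\Z^h$. Rings and subrings need not have an identity.

The degrees are rational numbers \cite{dSG}, but to determine them is a long-standing problem; see \cite[Problem~4.5]{Voll}. Klopsch, improving on Segal, showed that $\alpha(G)\ge(3-2\sqrt2)h-O(1)$; cf.~\cite[Chapter~5]{LS}. The best general upper bounds known to us \cite{Sulca} differ from the trivial bound $h$ by a bounded amount. Most known values come from explicit formulae for the Euler factors. Such formulae cannot be expected in general, as these factors may vary wildly with the prime even for free nilpotent groups \cite{dSL}.

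In this article we give an asymptotic formula for $\alpha(G)$ which holds for all $G$. For a finitely generated $\Zp$-module $V$ and $s\ge0$, set
$$r_j(V)=\dim_{\F_p}p^{j-1}V/p^jV,\qquad
\Phi_s(V)=\frac14\sum_{j\ge1}\big(r_j(V)-s\big)_+^2\in[0,\infty],$$
where $x_+=\max(x,0)$. Let $\wh G^p$ be the pro-$p$ completion of $G$, and let $\beta_p(G)$ be the least $s\ge0$ such that
\begin{equation}\label{equ:beta.group}
\Phi_s\big(H/[H,H]\big)\le s\log_p|\wh G^p:H|\quad\text{for all open }H\le\wh G^p.
\end{equation}
Similarly, let $\beta_p(L)$ be the least $s\ge 0$ such that
\begin{equation}\label{equ:beta.ring}
\Phi_s(P/P^2)\le s\log_p|L_p:P|\quad\text{for all open subrings }P\text{ of }L_p=L\otimes\Zp.
\end{equation}
In both cases put $\beta=\limsup_{p\to\infty}\beta_p$. Informally, $\beta$ is the largest rate of growth that can be observed inside a single abelian section. Our main result says that nothing else matters to first order.

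\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $G$ as above,
$$\beta(G)-1\le\alpha(G)\le\beta(G)+Ch^{11/12}.$$
The same inequalities hold for every Lie or associative ring $L$ of rank $h\ge1$.
\end{thm}

Write $\gamma=3-2\sqrt2$, so that $(1-\gamma)^2=4\gamma$. Taking $P=pL_p$ in \eqref{equ:beta.ring} gives $\beta_p\ge\gamma h$. Hence $\alpha/\beta\to1$ as $h\to\infty$, uniformly over all groups and rings in the theorem.

Schein and Voll \cite[Section~1.2]{SV}, having computed Euler factors for the Heisenberg groups over number rings, ask how the normal subgroup growth of $\bfG(\mcO_K)$ varies with the number field $K$ for an arbitrary unipotent group scheme $\bfG$ over $\Z$. They raise the same question for subgroup growth. Normal zeta functions of further families of class two were computed in \cite{CSV}, and Sulca \cite{Sulca} proved that the two degrees depend only on $\bfG$ and $[K:\Q]$. We determine this dependence asymptotically. Define $\beta^\nl$ in the same way as $\beta$, but using the quotients $H/[H,\wh G^p]$ for open normal subgroups $H$, respectively $J/(JL_p+L_pJ)$ for open ideals $J$.

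\begin{thm}\label{thm:base}
Let $\bfG$ be a unipotent group scheme over $\Z$ such that $G=\bfG(\Z)$ has Hirsch length $h\ge1$. For every number field $K$ of degree $n$,
\begin{align*}
n\beta(G)-1&\le\alpha(\bfG(\mcO_K))\le n\beta(G)+C(hn)^{11/12},\\
n\beta^\nl(G)-1&\le\alpha^\nl(\bfG(\mcO_K))\le n\beta^\nl(G)+h+5.
\end{align*}
The same holds for $L\otimes\mcO_K$, where $L$ is a Lie or associative ring of rank $h$.
\end{thm}

The simplest ring, $L=\Z$, leads to Bhargava's problem of counting the orders of index at most $X$ in $\mcO_K$. For large $n$ the exponent of $X$ was known to lie between $\gamma n-O(1)$, by Brakenhoff \cite{Bra} (see also \cite{Isham}), and $n/2-7/6$, by Kaplan, Marcinek and Takloo-Bighash \cite{KMT}. We show that the lower bound is asymptotically correct, and that the same constant occurs much more widely.

\begin{thm}\label{thm:orders}
The following hold with absolute implied constants.
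\begin{enumerate}
\item Let $\mcO$ be an order in a semisimple associative $\Q$-algebra of dimension $h$, for instance in a number field of degree $h$. The series $\sum_R|\mcO:R|^{-s}$, taken over the orders $R\subseteq\mcO$, has abscissa of convergence $(3-2\sqrt2)h+O(h^{11/12})$.
\item If $d\ge3$ and $p\ge d^2$, then the first congruence subgroup of $\SL_d(\Zp)$ has degree of subgroup growth $(3-2\sqrt2)d^2+O(d^{11/6})$.
\end{enumerate}
\end{thm}

\subsection{Methodology}
The lower bounds come, as in the work of Segal, Klopsch and Brakenhoff, from counting subgroups of abelian sections. The upper bound is the new part. As stressed in \cite{SV}, subrings are defined by systems of quadratic equations, and we make no attempt to solve these. We construct instead a short list of subrings $P$ such that every subring $M$ nearly satisfies $P^2\subseteq M\subseteq P$ for some $P$ on the list. The point is that $R$ elements have $R^2$ products, which must be highly redundant once $R^2$ exceeds the rank. Hence a few elements of $M$ and of its annihilator nearly determine a one-sided normalizer of $M$, and then also $M^2$. The errors in this argument are proportional to the logarithm of the exponent of $L_p/M$. We remove this dependence by intersecting many subrings.

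That a few generators control most products is an idea from Sims's enumeration of $p$-groups \cite{Sims}, and the shape of our argument is that of the hypergraph container method \cite{BMS,ST}. Lemma~\ref{lem:rank} adapts to finite abelian groups the comparison of analytic rank and slice rank \cite{AKZ,CM}. Its averaging step follows Lampert \cite{Lampert}, and Lemma~\ref{lem:compress} is a variant of a theorem of Flanders \cite{Flanders}. The inequalities in Lemma~\ref{lem:matrix} are modelled on codimension estimates of Ab\'ert, Nikolov and Szegedy \cite{ANS}.

\subsection{Outlook}
Our upper bound for $\alpha$ is asymptotic and says nothing new for small $h$. In particular, the exact exponent in Theorem~\ref{thm:orders}(1) remains open. We do not expect $11/12$ to be optimal, but for Lie rings it cannot be replaced by a number below $1/2$; see Example~\ref{exm:sharp}. It would also be interesting to have an analogue of Theorem~\ref{thm:main} for the normal subgroups of an arbitrary nilpotent group.

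\section{Preliminaries}
Throughout, $p$ is a prime, modules are finitely generated $\Zp$-modules, and implied constants are absolute.

\subsection{Lattices}
The \emph{length} of a finite module is $\ell(V)=\log_p|V|$. For submodules $A,B$ of a common module we write
$$\ell(A/B)=\log_p|A:A\cap B|,$$
whether or not $B\subseteq A$. Then $\ell(A/B)\le\ell(A/E)+\ell(E/B)$ for any third submodule $E$. If $b$ is a bilinear map, $b(A,B)$ denotes the submodule generated by the values of $b$ on $A\times B$. In a ring we write $AB$ for this submodule, and $A^2=AA$.

Submodules of an $r$-generated module are $r$-generated. By counting chains one sees that such a module has at most $p^{rc}$ submodules of colength $c$. If it is finite, then by duality it also has at most $p^{rc}$ submodules of length $c$. We use these bounds without comment.

\subsection{Counting submodules}
Let $d_1\ge d_2\ge\cdots$ be non-negative integers with finite sum and $d_j\le r_j:=r_j(V)$. By Birkhoff's formula \cite{Butler}, the number of submodules $N\le V$ with $r_j(V/N)=d_j$ for all $j$ is
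\begin{equation}\label{equ:birkhoff}
\prod_{j\ge1}p^{d_{j+1}(r_j-d_j)}\binom{r_j-d_{j+1}}{d_j-d_{j+1}}_p.
\end{equation}
The $j$-th factor lies between $p^{d_j(r_j-d_j)}$ and $4p^{d_j(r_j-d_j)}$, and it equals $1$ if $d_j=0$.

\begin{lem}\label{lem:count}
Let $V$ be a module and $s>0$.
\begin{enumerate}
\item For each $e\ge0$, the module $V$ has at most $p^{(s+3)e+\Phi_s(V)}$ submodules of colength $e$.
\item If $c\ge0$ and $\Phi_s(V)>sc$, then for some $e\ge1$ the module $V$ has at least $p^{(s-1)(c+e)}$ submodules of colength $e$.
\end{enumerate}
\end{lem}

\begin{proof}
There are at most $2^e$ sequences $(d_j)$ with sum $e$, each with at most $e$ non-zero terms. Since $d(r-d)\le sd+\frac14(r-s)_+^2$ for $d\ge0$, part (1) follows from \eqref{equ:birkhoff}.

For (2), put $x_j=\frac12(r_j-s)_+$ and choose $J$ with $\sum_{j\le J}x_j^2>sc$. Let $d_j=\lceil x_j\rceil$ for $j\le J$ and $d_j=0$ for $j>J$, and put $e=\sum d_j$. If $d_j>0$, then
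$$d_j(r_j-d_j)-(s-1)d_j=d_j(2x_j+1-d_j)\ge x_j^2.$$
Hence $\sum d_j(r_j-d_j)\ge(s-1)e+sc$, and \eqref{equ:birkhoff} gives the claim.
\end{proof}

\begin{lem}\label{lem:convex}
Suppose that $V$ has a filtration whose successive factors are quotients of $V_1,\dots,V_n$. If $s_1,\dots,s_n>0$ and $s=\sum s_i$, then
$$\Phi_s(V)/s\le\sum_{i=1}^n\Phi_{s_i}(V_i)/s_i.$$
\end{lem}

\begin{proof}
For each $J$ we have
$$\sum_{j\le J}r_j(V)=\ell(V/p^JV)\le\sum_i\ell(V_i/p^JV_i)=\sum_{j\le J}\sum_ir_j(V_i).$$
Thus the non-increasing sequence $(r_j(V))_j$ is weakly majorized by $(\sum_ir_j(V_i))_j$. As $x\mapsto(x-s)_+^2$ is convex and non-decreasing, the Cauchy--Schwarz inequality gives
$$4\Phi_s(V)\le\sum_j\Big(\sum_i(r_j(V_i)-s_i)_+\Big)^2\le s\sum_j\sum_i\frac{(r_j(V_i)-s_i)_+^2}{s_i}.\qedhere$$
\end{proof}

\subsection{Bilinear maps}
In this subsection $U,V,W$ are finite abelian $p$-groups, and probabilities refer to the uniform distribution.

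\begin{lem}\label{lem:compress}
Let $\mathcal U$ be an additive group of homomorphisms $V\to W$, and let $\delta=\max_{u\in\mathcal U}\ell(uV)$. There are subgroups $V'\le V$ and $W'\le W$ with $\ell(V/V'),\ell(W')\le2\delta$ such that $uV'\subseteq W'$ for all $u\in\mathcal U$.
\end{lem}

\begin{proof}
We use induction on $\delta$, the case $\delta=0$ being clear. Let $u_0$ attain the maximum, and put $V_1=\ker u_0$ and $W_1=u_0V$. Given $u\in\mathcal U$, let $d=\ell(uV_1/W_1)$. The sum of $uV$ and $(u+u_0)V$ contains $W_1+uV_1$, and their intersection contains $uV_1$. Therefore
$$2\delta\ge\ell(uV)+\ell((u+u_0)V)\ge(\delta+d)+d,$$
so $d\le\delta/2$. Now apply the inductive hypothesis to the induced maps $V_1\to W/W_1$, noting that $\ell(V/V_1)=\ell(W_1)=\delta$.
\end{proof}

\begin{lem}\label{lem:rank}
Let $b:U\times V\to W$ be bilinear, with $\Pr[b(u,v)=0]\ge p^{-\delta}$. There are subgroups $U'\le U$, $V'\le V$ and $W'\le W$ such that $b(U',V')\subseteq W'$ and $\ell(U/U'),\ell(V/V'),\ell(W')\le8\delta$.
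\end{lem}

\begin{proof}
Choose $(u,v)$ uniformly in the zero set $Z$ of $b$. A given $u$ occurs with probability $|V|p^{-\ell(b(u,V))}/|Z|$, so the mean of $p^{\ell(b(u,V))}$ is $|U||V|/|Z|\le p^\delta$. By Jensen's inequality the mean of $\ell(b(u,V))$ is at most $\delta$. The same holds for $\ell(b(U,v))$.

Conditionally on $v$, the element $u$ is uniform in the kernel of $b(\cdot,v)$, which has colength $\ell(b(U,v))$. Hence one such kernel $U'$ has colength at most $2\delta$ and is such that $\ell(b(u,V))$ has mean at most $2\delta$ on $U'$. Averaging the inequality
$$\ell(b(u,V))\le\ell(b(u',V))+\ell(b(u-u',V))$$
over $u'\in U'$ shows that $\ell(b(u,V))\le4\delta$ for \emph{every} $u\in U'$. Lemma~\ref{lem:compress} completes the proof.
\end{proof}

\begin{pro}\label{pro:bilinear}
Let $b:U\times V\to W$ be bilinear. Assume that $U,V,W$ are killed by $p^k$, where $k\ge1$, and that $W$ is generated by $h\le p$ elements. There are subgroups $U_0,U'\le U$ and $V_0,V'\le V$, and a subgroup $W'$ with $b(U_0,V_0)\le W'\le W$, such that
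\begin{enumerate}
\item $U_0$ and $V_0$ are generated by at most $6h^{3/4}$ elements each;
\item $\ell(U/U')$, $\ell(V/V')$ and $\ell(W'/b(U_0,V_0))$ are $O(kh^{1/4})$;
\item $b(U',V')\subseteq W'$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $\tau=h^{1/4}$ and $R=\lceil6h^{3/4}\rceil$. Choose $u_1,\dots,u_R\in U$ and $v_1,\dots,v_R\in V$ independently at random, and consider the $R\times R$ array $(b(u_i,v_j))$. Call a position $(i,j)$ \emph{good} if its entry lies in the subgroup generated by all entries outside row $i$ and column $j$, at most $\tau$ other entries of row $i$, and at most $\tau$ other entries of column $j$.

By Nakayama's lemma there is a set $S$ of at most $h$ positions whose entries generate the same subgroup as the whole array. At most $h/\tau\le R/6$ rows contain more than $\tau$ members of $S$, and likewise for columns. Every position outside these rows, these columns and $S$ is good. As $h\le R^2/6$, at least half of all positions are good. By symmetry, $(R,R)$ is good with probability at least $1/2$.

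Fix the $u_i,v_i$ with $i<R$ so that the conditional probability is at least $1/2$. Let $U_0$ and $V_0$ be the subgroups they generate, and put $W_0=b(U_0,V_0)$. For at least half of the pairs $(u,v)\in U\times V$ we then have
$$b(u,v)\equiv b(u_0,v)+b(u,v_0)\pmod{W_0},$$
where $u_0$ is a linear combination of at most $\tau$ of the $u_i$, and $v_0$ of at most $\tau$ of the $v_i$. Equivalently, $b(u-u_0,v-v_0)\in W_0$. Since $R\le7h\le p^4$, the number of possible pairs $(u_0,v_0)$ is at most $(Rp^k)^{2\tau}=p^{O(k\tau)}$. Hence
$$\Pr[b(u,v)\in W_0]\ge p^{-O(k\tau)}.$$
Apply Lemma~\ref{lem:rank} to the induced map $U\times V\to W/W_0$.
\end{proof}

\subsection{Linearization}\label{sec:lin}
All the zeta functions considered here have Euler products. We rely on the following known facts.

\begin{itemize}
\item[(F1)] The degrees $\alpha$ and $\alpha^\nl$ do not change if finitely many Euler factors are omitted \cite{dSG}.
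\item[(F2)] Let $L$ be a Lie ring which is a lattice in the rational Mal'cev Lie algebra of $G$. For almost all $p$ the Euler factors of $G$ and of $L$ agree \cite[Theorem~4.1]{GSS}. Hence $\alpha(G)=\alpha(L)$ and $\alpha^\nl(G)=\alpha^\nl(L)$.
\item[(F3)] If $L_1\otimes\C\cong L_2\otimes\C$, then $\alpha(L_1)=\alpha(L_2)$ and $\alpha^\nl(L_1)=\alpha^\nl(L_2)$ \cite{Sulca}.
\end{itemize}

For large $p$, the Lazard correspondence underlying (F2) matches open subgroups with open subrings and normal subgroups with ideals. It preserves indices and the abelian quotients in the definitions of $\beta_p$ and $\beta_p^\nl$. Thus $\beta(G)=\beta(L)$ and $\beta^\nl(G)=\beta^\nl(L)$. If $G=\bfG(\Z)$, then $L\otimes\mcO_K$ is a Lie ring associated with $\bfG(\mcO_K)$. It therefore suffices to prove Theorems~\ref{thm:main} and~\ref{thm:base} for rings.

\section{Computation of the degree}

\subsection{The set-up}
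Let $\mcL$ be a Lie or associative $\Zp$-algebra which is free of rank $h\ge1$ as a module. Define $\beta_p=\beta_p(\mcL)$ by \eqref{equ:beta.ring}. The least admissible $s$ exists by monotone convergence, and $\gamma h\le\beta_p\le h$. We shall prove the following local statement.

\begin{thm}\label{thm:local}
If $p\ge h$, then for all $e\ge0$ the number of subrings of $\mcL$ of index $p^e$ is at most $p^{(\beta_p+O(h^{11/12}))e}$.
\end{thm}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
Let $s>\beta(L)$. Almost all primes satisfy $p\ge h$ and $\beta_p\le s$. By Theorem~\ref{thm:local}, the product of their Euler factors converges to the right of $s+O(h^{11/12})+1$. The upper bound follows from (F1).

Now let $0<s<\beta(L)$. For infinitely many $p$ there is an open subring $P$ of $L_p$ with $\Phi_s(P/P^2)>s\,\ell(L_p/P)$. Every submodule between $P^2$ and $P$ is a subring. So Lemma~\ref{lem:count}(2) provides, for each of these primes, a power $m>1$ of $p$ with $a_m(L)\ge m^{s-1}$. Hence $\zeta_L(s-1)$ diverges.
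\end{proof}

For the rest of this section we assume that $p\ge h$.

\subsection{The case of bounded exponent}
Fix $k\ge1$. We first consider the subrings which contain $p^k\mcL$.

\begin{pro}\label{pro:container}
There is a set $\mathcal A$ of at most $p^{O(kh^{7/4})}$ open submodules of $\mcL$ with the following property. For every subring $M\supseteq p^k\mcL$ there is $A\in\mathcal A$ such that $\ell(M/A)$ and $\ell(A^2/M)$ are $O(kh^{1/4})$.
\end{pro}

\begin{proof}
We may work in the finite ring $\Lambda=\mcL/p^k\mcL$ and take preimages at the end. Let $\Lambda^\vee$ be the dual group, and write $\perp$ for annihilators. Call a length \emph{small} if it is $O(kh^{1/4})$. Say that an object constructed from $M$ has \emph{few values} if it takes at most $p^{O(kh^{7/4})}$ values as $M$ varies. Subgroups of $\Lambda$ or $\Lambda^\vee$ with at most $6h^{3/4}$ generators have few values. So does any subgroup obtained from one with few values by passing to a subgroup or an overgroup of small relative length.

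Define $b:\Lambda\times\Lambda^\vee\to\Lambda^\vee$ by $b(x,\chi)(y)=\chi(xy)$. Since $M$ is a subring, $b$ restricts to a map $M\times M^\perp\to M^\perp$, to which we apply Proposition~\ref{pro:bilinear}. Write
$$M_1=U',\qquad N=(V')^\perp,\qquad A_1=(W')^\perp.$$
Then $M_1\subseteq M\subseteq N$, and $\ell(M/M_1)$ and $\ell(N/M)$ are small. Moreover $M\subseteq A_1$. The subgroup $A_1$ has few values, because $U_0$, $V_0$, $b(U_0,V_0)$ and hence $W'$ do. Finally, the inclusion $b(U',V')\subseteq W'$ says that $M_1A_1\subseteq N$.

Next apply Proposition~\ref{pro:bilinear} to the multiplication $M_1\times A_1\to N$. We obtain subgroups $M_2\le M_1$ and $A_2\le A_1$ of small colength, and a subgroup $B\le N$, such that $M_2A_2\subseteq B$. Both $A_2$ and $B$ have few values, for the same reasons as before. Hence so does
$$A=\{a\in A_2\mid aA_2\subseteq B\}.$$
As $A\supseteq M_2\cap A_2$, the length $\ell(M/A)\le\ell(M/M_2)+\ell(A_1/A_2)$ is small. As $A^2\subseteq B\subseteq N$, so is $\ell(A^2/M)$.
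\end{proof}

The modules $A$ need not be subrings. The next lemma repairs this. It is the only step of the proof of Theorem~\ref{thm:local} which uses associativity or the Jacobi identity.

\begin{lem}\label{lem:stable}
Let $A$ be an open submodule of $\mcL$, and let $\delta=\ell(A^2/A)$. There is an open subring $P$ with $P^2\subseteq A^2$ and $\ell(A/P)\le3\delta\sqrt h$.
\end{lem}

\begin{proof}
Put $j=\lfloor\delta/\sqrt h\rfloor$, $A_1=p^jA$ and $E=A_1+A_1^2$. Then $\ell(A/A_1)=jh\le\delta\sqrt h$, and
$$E/A_1\cong p^j\big((A+A^2)/A\big).$$
This module has length at most $\delta$ and needs at most $\delta/(j+1)\le\sqrt h$ generators. By Nakayama's lemma it is generated by the images of products $a_ia_i'$ with $a_i,a_i'\in A_1$ and $1\le i\le\sqrt h$. Define
$$P=\{x\in E\mid xE\subseteq A_1^2\}.$$
Clearly $P^2\subseteq A_1^2\subseteq E$. Let $x,y\in P$ and $z\in E$. Then $(xy)z$ equals $x(yz)$ in the associative case and $x(yz)-y(xz)$ in the Lie case. Since $yz,xz\in A_1^2\subseteq E$, it lies in $A_1^2$. So $P$ is a subring.

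Suppose that $x\in A_1$ satisfies $xa_i,xa_i'\in A_1$ for all $i$. Then $x(a_ia_i')$, which equals $(xa_i)a_i'$ or $(xa_i)a_i'+a_i(xa_i')$, lies in $A_1^2$. Hence $x\in P$. Each of these at most $2\sqrt h$ conditions on $x$ defines a submodule of $A_1$ of colength at most $\ell(E/A_1)\le\delta$. Thus $\ell(A_1/P)\le2\delta\sqrt h$.
\end{proof}

\begin{pro}\label{pro:bounded}
Put $\sigma=\beta_p+4$. For all $k\ge0$,
$$Z_k:=\sum_{M\supseteq p^k\mcL}p^{-\sigma\ell(\mcL/M)}\le p^{O(kh^{7/4})},$$
where $M$ runs over subrings.
\end{pro}

\begin{proof}
As $Z_0=1$, let $k\ge1$. If $A$ is attached to $M$ by Proposition~\ref{pro:container}, then $\ell(A^2/A)\le\ell(A^2/M)+\ell(M/A)=O(kh^{1/4})$. Choose one subring $P$ for each such $A$ by Lemma~\ref{lem:stable}. We obtain a list of $p^{O(kh^{7/4})}$ open subrings and a number $\delta=O(kh^{3/4})$ such that every $M\supseteq p^k\mcL$ satisfies
$$\ell(M/P)\le\delta,\qquad\ell(P^2/M)\le\delta$$
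for some $P$ on the list.

Fix $P$, and consider those $M$ with these properties which have colength $e$ in $\mcL$. The module $M^\circ=(M+P^2)\cap P$ lies between $P^2$ and $P$, and $\ell(M/M^\circ),\ell(M^\circ/M)\le\delta$. Each $M^\circ$ therefore arises from at most $p^{O(h\delta)}$ subrings $M$: first choose $M\cap M^\circ$, and then $M$. Also $\ell(P/M^\circ)\le e+\delta-\ell(\mcL/P)$. By Lemma~\ref{lem:count}(1) and \eqref{equ:beta.ring}, the number of possible $M^\circ$ is at most
$$\sum_{0\le c\le e+\delta-\ell(\mcL/P)}p^{(\beta_p+3)c+\beta_p\ell(\mcL/P)}\le2p^{(\beta_p+3)(e+\delta)}.$$
Since $\beta_p\le h$, there are altogether at most $p^{(\beta_p+3)e+O(kh^{7/4})}$ subrings $M\supseteq p^k\mcL$ of colength $e$. Now sum over $e$.
\end{proof}

\subsection{The general case}
Proposition~\ref{pro:bounded} is too weak when $\mcL/M$ has a few very long cyclic factors. We treat these separately, using that subrings are closed under intersection.

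\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $e\ge1$. Put
$$\Delta=h^{11/12},\qquad D_i=2^{-i}h^{5/6},\qquad k_i=\lfloor e/D_i\rfloor,$$
and let $I=O(\log2h)$ be the least index with $D_I<1$. To a subring $M$ of colength $e$ attach the subrings $M_i=M+p^{k_i}\mcL$. They form a chain $M_0\supseteq\dots\supseteq M_I=M$. The module $M_i/M_{i+1}$ is a quotient of $p^{k_i}(\mcL/M)$, so it needs at most $e/(k_i+1)<D_i$ generators.

For $0\le i<I$ and a subring $N$ of colength at most $e$, let $\mathcal F_i(N)$ be the set of subrings $N'$ such that $p^{k_{i+1}}\mcL\subseteq N'\subseteq N$ and $N/N'$ needs at most $D_i$ generators. Set
$$Y_i(N)=\sum_{N'\in\mathcal F_i(N)}p^{-(\sigma+2\Delta+1)\ell(N/N')}.$$
Summing over the chains $(M_i)$ gives
\begin{equation}\label{equ:chain}
a_{p^e}(\mcL)\,p^{-(\sigma+2\Delta+1)e}\le Z_{k_0}\prod_{i=0}^{I-1}\max_NY_i(N).
\end{equation}

Let $t=\lceil\Delta/D_i\rceil$, so that $tD_i\le2\Delta$. Expand $Y_i(N)^t$ as a sum over tuples $(N_1,\dots,N_t)$, and collect the tuples with a given intersection $N''$. This intersection is a subring containing $p^{k_{i+1}}\mcL$. Since $N/N''$ embeds in $\bigoplus_aN/N_a$, it needs at most $2\Delta$ generators, and $\ell(N/N'')\le\sum_a\ell(N/N_a)$. In particular $N/N''$ has at most $p^{2\Delta c}$ submodules of colength $c$. So the tuples with intersection $N''$ contribute at most
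$$p^{-\sigma\ell(N/N'')}\Big(\sum_{c\ge0}p^{2\Delta c}p^{-(2\Delta+1)c}\Big)^t\le2^tp^{-\sigma\ell(N/N'')}.$$
Summing over $N''$, we find that $Y_i(N)^t\le2^tp^{\sigma e}Z_{k_{i+1}}$. We have $\sigma\le h+4$ and $k_{i+1}\le2e/D_i$. Proposition~\ref{pro:bounded} therefore yields
$$\log_pY_i(N)\le1+\frac{D_i}{\Delta}\,O\Big(he+\frac{eh^{7/4}}{D_i}\Big)=O\big(e(2^{-i}h^{11/12}+h^{5/6})\big).$$
The sum of these bounds over $i<I$ is $O(eh^{11/12})$. By the same proposition, $\log_pZ_{k_0}=O(k_0h^{7/4})=O(eh^{11/12})$. The theorem now follows from \eqref{equ:chain}.
\end{proof}

\section{Computation of the numbers $\beta$}

\subsection{Base extension}

\begin{lem}\label{lem:product}
We have $\beta_p(\mcL_1\times\dots\times\mcL_n)\le\sum_i\beta_p(\mcL_i)$ and $\beta_p(\mcL^n)=n\beta_p(\mcL)$, where $\mcL^n$ denotes the direct power.
\end{lem}

\begin{proof}
Let $P$ be an open subring of the product. Let $Q_i$, respectively $Q_i'$, consist of the $i$-th coordinates of those elements of $P$, respectively $P^2$, whose later coordinates vanish. Then $Q_i^2\subseteq Q_i'\subseteq Q_i$, and $P$ has colength $\sum\ell(\mcL_i/Q_i)$. The module $P/P^2$ has a filtration with factors $Q_i/Q_i'$, which are quotients of the $Q_i/Q_i^2$. Lemma~\ref{lem:convex} with $s_i=\beta_p(\mcL_i)$ gives the inequality. For the reverse inequality in $\mcL^n$, use the subrings $P\times\dots\times P$ and the identity
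\begin{equation}\label{equ:power}
\Phi_{ns}(V^{\oplus n})=n^2\Phi_s(V).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
By (F3) we may replace $L\otimes\mcO_K$ by the direct power $L^n$. The statement on $\alpha$ then follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:product}.

For an open ideal $J$ of $L_p$ write $J^*=JL_p+L_pJ$. If $J_1,\dots,J_n$ are open ideals, then every submodule $M$ with
\begin{equation}\label{equ:ideal}
J_1^*\times\dots\times J_n^*\subseteq M\subseteq J_1\times\dots\times J_n
\end{equation}
is an ideal of $L_p^n$. Conversely, an open ideal $M$ satisfies \eqref{equ:ideal} for its projections $J_i$.

Let $0<s<\beta^\nl(L)$. For infinitely many $p$ there is an ideal $J$ with $\Phi_s(J/J^*)>s\,\ell(L_p/J)$. Take all $J_i$ equal to $J$. By \eqref{equ:power} and Lemma~\ref{lem:count}(2), the ideal zeta function of $L^n$ diverges at $ns-1$. This proves the lower bound, which is trivial if $\beta^\nl(L)=0$.

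Let $s>\beta^\nl(L)$, and let $p\ge n$ satisfy $\beta_p^\nl\le s$. There are at most $n^cp^{hc}\le p^{(h+1)c}$ tuples $(J_i)$ of total colength $c$. For each of them, $\Phi_{ns}(\bigoplus J_i/J_i^*)\le nsc$ by Lemma~\ref{lem:convex}. Lemma~\ref{lem:count}(1) now gives
$$a^\nl_{p^e}(L^n)\le\sum_{c=0}^ep^{(h+1)c+(ns+3)(e-c)+nsc}\le p^{(ns+h+4)e}.$$
Together with (F1), this implies $\alpha^\nl(L^n)\le ns+h+5$.
\end{proof}

\subsection{Matrix rings}
Suppose that a finite module $V$ has at most $h$ generators. As $(r-\gamma h)_+^2\le4\gamma hr$ for $0\le r\le h$, we have
\begin{equation}\label{equ:chord}
\Phi_{\gamma h}(V)\le\gamma h\,\ell(V).
\end{equation}

\begin{lem}\label{lem:matrix}
For every prime $p$ we have $\beta_p(\Mat_d(\Zp))=\gamma d^2$. If $d\ge3$, then $\beta_p(\mathfrak{sl}_d(\Zp))\le\gamma(d^2-1)(1+2/d)$.
\end{lem}

\begin{proof}
By \eqref{equ:chord} it suffices to show, for every open subring $P$, that $\ell(\mcL/P^2)\le2\ell(\mcL/P)$ in the first case and $\ell(\mcL/P^2)\le(2+2/d)\ell(\mcL/P)$ in the second. Choose real numbers $x_i,y_i,z_i$, for $1\le i\le d$, which are linearly independent over $\Q$.

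Let $\mcL=\Mat_d(\Zp)$. We order the matrix units $E_{ij}$ in three ways, by the weights $x_i-y_j$, $y_i-z_j$ and $x_i-z_j$. Let $a_{ij}$ be the least valuation of the leading coefficient of an element of $P$ whose leading term, in the first order, is a multiple of $E_{ij}$. Define $b_{ij}$ likewise for $P$ and the second order, and $c_{ij}$ for $P^2$ and the third. Then
$$\sum a_{ij}=\sum b_{ij}=\ell(\mcL/P),\qquad\sum c_{ij}=\ell(\mcL/P^2).$$
The weights add under $E_{ik}E_{kj}=E_{ij}$, so $c_{ij}\le a_{ik}+b_{kj}$ for all $k$. Average over $k$ and sum over $i,j$.

Let $\mcL=\mathfrak{sl}_d(\Zp)$. We give $E_{ij}$ the weight $x_i-x_j$ for $i\ne j$, and the diagonal subring $\mathfrak h$ the weight $0$. Define $a_{ij}$ for $P$ and $c_{ij}$ for $P^2$ as before, for $i\ne j$. Then $\sum a_{ij}\le\ell(\mcL/P)$ and $\ell(\mcL/P^2)=\sum c_{ij}+c_0$, where $c_0$ is the colength in $\mathfrak h$ of the module of leading terms of weight $0$ of $P^2$. We have $c_{ij}\le a_{ik}+a_{kj}$ for $k\ne i,j$, and averaging gives $\sum c_{ij}\le2\sum a_{ij}$. The elements $p^{a_{ij}+a_{ji}}(E_{ii}-E_{jj})$ are leading terms of $P^2$, and for fixed $i$ the $E_{ii}-E_{jj}$ form a basis of $\mathfrak h$. Averaging over $i$ gives $c_0\le\frac2d\sum a_{ij}$.
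\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}]
(1) By (F3), $\alpha(\mcO)=\alpha(L)$ for a product $L$ of rings $\Mat_{d_i}(\Z)$ with $\sum d_i^2=h$. Lemmas~\ref{lem:product} and~\ref{lem:matrix} give $\beta(L)=\gamma h$, so the upper bound follows from Theorem~\ref{thm:main}. For the lower bound we use Brakenhoff's construction. Every subgroup between $\Z+p^2\mcO$ and $\Z+p\mcO$ is an order. Apply Lemma~\ref{lem:count}(2) to the quotient $\F_p^{h-1}$, with $c=h-1$ and $0<s<\gamma(h-1)$, for all $p$. It shows that the abscissa is at least $\gamma(h-1)-1$.

(2) Let $\mcL=\mathfrak{sl}_d(\Zp)$, of rank $h=d^2-1<p$. The group in question is uniform, with Lie lattice $p\mcL$. Since its dimension is less than $p$, its open subgroups correspond bijectively to the open subrings of $p\mcL$, with the same indices \cite{GSK}. These are subrings of $\mcL$, so Theorem~\ref{thm:local} and Lemma~\ref{lem:matrix} give the upper bound. For every $k\ge1$, all submodules between $p^{2k}\mcL$ and $p^k\mcL$ are subrings. Lemma~\ref{lem:count}(2), with $c=kh$ and $0<s<\gamma h$, shows that the degree is at least $\gamma h-1$.
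\end{proof}

\begin{exm}
We illustrate Theorem~\ref{thm:base} for the free class-$2$-nilpotent group $F$ on $d\ge2$ generators; the case $d=2$ is the Heisenberg group. Here $L_p=T\oplus\wedge^2T$ with $T=\Zp^d$, and $h=\binom{d+1}2$. We claim that
$$\beta(F)=d\max\Big\{1,\ \tfrac12\big(\sqrt{d+2}-1\big)^2\Big\},\qquad
\beta^\nl(F)=d\max\Big\{1,\ \Big(\sqrt{\tfrac{d+3}2}-1\Big)^2\Big\}.$$
Both numbers are at least $d$, because $L_p/L_p^2\cong\Zp^d$. So let $d\le s\le h$. By convexity,
\begin{equation}\label{equ:free}
(d+\mu-s)_+^2\le\mu(h-s)^2\Big/\binom d2\qquad\text{for }0\le\mu\le\binom d2.
\end{equation}
If an open subring $P$ has image $S$ in $T$, then $P/P^2\cong\Zp^d\oplus N$ with $N\le\wedge^2T/\wedge^2S$. Thus $\ell(N)\le(d-1)\ell(T/S)$, and \eqref{equ:free} gives
$$\Phi_s(P/P^2)\le\frac{(h-s)^2}{2d}\,\ell(L_p/P).$$
If $P$ is an ideal, then $P/P^*\cong\Zp^d\oplus N$ with $N\le\wedge^2(T/S)$. Thus $r_j(N)\le\frac{d-1}2r_j(T/S)$, and
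$$\Phi_s(P/P^*)\le\frac{(h-s)^2}{4d}\,\ell(L_p/P).$$
Both bounds are attained by $P=pT\oplus\wedge^2T$. Solving $(h-s)^2=2ds$ and $(h-s)^2=4ds$ proves the claim. For instance, if $d=4$, then the degree of subgroup growth over $\mcO_K$ is asymptotic to $(14-4\sqrt6)[K:\Q]$. The limiting slope is irrational, although each degree is rational.
\end{exm}

\begin{exm}\label{exm:sharp}
Let $h\ge3$, and let $L=\Z x\oplus\Z^{h-1}$ be the Lie ring in which $\Z^{h-1}$ is abelian and $[x,v]=v$ for $v\in\Z^{h-1}$. Every additive subgroup is a subring, so $\alpha(L)=h$. If an open subring $P$ projects onto $p^k\Zp x$, then $P/P^2\cong\Zp\oplus(\Z/p^k)^{h-1}$, and the least possible colength of $P$ is $k$. Hence $\beta(L)=(\sqrt{h+1}-1)^2$, and $\alpha(L)-\beta(L)=2\sqrt{h+1}-2$.
\end{exm}

\end{document}
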